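\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}

\begin{document}

\title[Vinogradov's theorem for convex sequences]{Vinogradov's mean value theorem for convex sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Vinogradov's mean value theorem remains true, with a uniform constant, when the top power $n^k$ is replaced with an arbitrary real sequence whose $k$-th differences are positive. No smoothness, growth or arithmetic condition is imposed. It follows that every such sequence obeys the optimal additive energy and sumset bounds, up to $N^\epsilon$, as soon as there are $k(k+1)/2$ summands. Earlier results needed exponentially many summands, and did not reach the optimal energy exponent.
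\end{abstract}
\maketitle

\section{Convexity and discrete restriction}

We write $e(t)=e^{2\pi it}$. The $s$-energy of a finite set $\Lambda\subset\R^k$ is the number $\E_s(\Lambda)$ of solutions of
$$\lambda_1+\ldots+\lambda_s=\lambda_{s+1}+\ldots+\lambda_{2s},\qquad \lambda_i\in\Lambda.$$
The model estimate for points on a curve is the main conjecture in Vinogradov's mean value theorem. It is classical for $k=2$, and is due to Wooley for $k=3$ and to Bourgain, Demeter and Guth for $k\ge4$.

\begin{theorem}[\cite{Wo1}, \cite{BDG}]\label{vin}
Let $\Lambda=\{(n,n^2,\ldots,n^k):1\le n\le N\}$. Then
$$\E_s(\Lambda)\lesssim_\epsilon N^\epsilon\big(N^s+N^{2s-\frac{k(k+1)}2}\big).$$
\end{theorem}

Behind it stands a decoupling inequality, which we will use in degrees smaller than $k$. For $l=1$ it is Plancherel's theorem, and for $l=2$ it is from \cite{BD}.

\begin{theorem}[\cite{BDG}, see also \cite{GLYZ}]\label{dec}
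Let $l\ge1$ and $0<\theta<1$. Let $\omega$ run over pairwise disjoint subintervals of $[-1,1]$ of length $\theta$. Assume $F_\omega:\R^l\to\C$ is Fourier supported in the $\theta^l$-neighborhood of $\{(\tau,\ldots,\tau^l):\tau\in\omega\}$. Then
$$\Big\|\sum_\omega F_\omega\Big\|_{l(l+1)}\lesssim_\epsilon\theta^{-\epsilon}\Big(\sum_\omega\|F_\omega\|_{l(l+1)}^2\Big)^{1/2}.$$
\end{theorem}

Decoupling needs quantitative curvature, and its loss depends on the separation of the points. Demeter \cite{De} proposed that the energy estimates should hold with a loss depending only on the number of points. He proved this for the paraboloid in $\R^3$, and asked about the sphere, the parabola and the circle. These questions have now been answered. Jing and Wu \cite{JW} treated algebraic surfaces in $\R^3$. Cushman, Demeter and Wu \cite{CDW} proved that
\begin{equation}\label{cdw}
\E_3(\Lambda)\lesssim_\epsilon|\Lambda|^{3+\epsilon}
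\end{equation}
for each finite subset of each strictly convex planar curve, with a constant independent of the curve. A decoupling theorem for general convex planar curves, with a scale dependent loss, had been obtained by Roy \cite{Ro}.

In degree two, then, Theorem \ref{vin} is a statement about convexity. One is led to expect the same in each degree.

\begin{conjecture}\label{conj}
Let $\Lambda=\{\lambda_1,\ldots,\lambda_N\}\subset\R^k$ satisfy
$$\det(\lambda_{n_1}-\lambda_{n_0},\ldots,\lambda_{n_k}-\lambda_{n_0})>0\qquad\text{whenever }n_0<\ldots<n_k.$$
Then the bound in Theorem \ref{vin} holds for $\Lambda$.
\end{conjecture}

The case most studied in additive combinatorics is that of convex sequences. Let $\Delta a_n=a_{n+1}-a_n$. We call a real sequence $a_1,\ldots,a_N$ \emph{convex of order $k$} if $\Delta^ka_n>0$ for $1\le n\le N-k$. This is equivalent with the hypothesis of Conjecture \ref{conj} for the points
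$$\gamma(n)=(n,\ldots,n^{k-1},a_n).$$
Such sequences have no regularity to speak of, since the positive numbers $\Delta^ka_n$ can be prescribed at will.

Let $\E_s(a)$ count the solutions of $a_{n_1}+\ldots+a_{n_s}=a_{n_{s+1}}+\ldots+a_{n_{2s}}$. The example $a_n=n^k$ shows that one cannot improve on $\E_s(a)\lesssim N^{2s-k}$.

For $k=2$, Iosevich, Konyagin, Rudnev and Ten \cite{IKRT} proved $\E_s(a)\lesssim N^{2s-2+2^{1-s}}$, while \eqref{cdw} gives the essentially sharp bound for $s\ge3$. For general $k$, Hanson, Roche-Newton and Rudnev \cite{HRR} showed that the set $A$ of values of an increasing sequence with positive differences of all orders up to $k$ satisfies
\begin{equation}\label{hrr}
|2^{k-1}A-(2^{k-1}-1)A|\gtrsim N^k.
\end{equation}
Bradshaw, Hanson and Rudnev \cite{BHR} proved an energy estimate with $s=2^{k-1}$, whose exponent exceeds $2s-k$ by a positive constant. To our knowledge, when $k\ge3$ the bound $N^{2s-k+\epsilon}$ was not known for any fixed $s$.

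\section{New results}

We prove Conjecture \ref{conj} for convex sequences of every order. This will follow from a discrete restriction estimate at the critical exponent.

\begin{theorem}\label{main}
Let $k\ge2$, $p=k(k+1)$ and $r=2+\frac4{k^2-3}$. Let $a_1,\ldots,a_N$ be real numbers with $\Delta^ka_n\ge1$ for $1\le n\le N-k$. Then for each $c_n\in\C$ and $\epsilon>0$,
$$\Big\|\sum_{n=1}^Nc_ne(nx_1+\ldots+n^{k-1}x_{k-1}+a_nx_k)\Big\|_{L^p([0,1]^k)}\lesssim_\epsilon N^{\frac12-\frac1r+\epsilon}\|c\|_{l^r}.$$
The implicit constant depends only on $k$ and $\epsilon$.
\end{theorem}

Note that no upper bound is placed on $a_n$ or on its differences. For bounded coefficients we get square root cancellation, up to $N^\epsilon$.

\begin{theorem}\label{count}
Under the same hypothesis, for each $s\ge1$ the system
\begin{equation}\label{system}
\sum_{i=1}^s(n_i^j-n_{s+i}^j)=0\quad(1\le j\le k-1),\qquad\Big|\sum_{i=1}^s(a_{n_i}-a_{n_{s+i}})\Big|\le1
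\end{equation}
has $\lesssim_\epsilon N^\epsilon\big(N^s+N^{2s-\frac{k(k+1)}2}\big)$ solutions with $1\le n_i\le N$.
\end{theorem}

\begin{proof}
Let $f$ be the sum in Theorem \ref{main} with $c_n=1$. The Fourier transform of $(1-2|x_k|)_+$ is nonnegative, and it is $\gtrsim1$ on $[-1,1]$. Since $|f|$ is even, the number of solutions is $\lesssim\int_{[0,1]^k}|f|^{2s}$. Use Theorem \ref{main} together with H\"older's inequality if $2s\le p$, and together with $|f|\le N$ if $2s>p$.
\end{proof}

Each sequence which is convex of order $k$ satisfies $\Delta^ka_n\ge1$ after multiplication by a large constant. So Theorem \ref{count} contains the promised case of Conjecture \ref{conj}. Taking $a_n=n^k$ we recover Theorem \ref{vin}, which also shows that the bound is sharp up to $N^\epsilon$.

Here is the consequence for a single equation.

\begin{theorem}\label{energy}
Let $a_1,\ldots,a_N$ be convex of order $k$, with set of values $A$. Then for $s\ge\frac{k(k+1)}2$
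$$\E_s(a)\lesssim_\epsilon N^{2s-k+\epsilon},$$
and each sumset $\pm A\pm\ldots\pm A$ with $s$ summands has $\gtrsim_\epsilon N^{k-\epsilon}$ elements. Moreover,
\begin{equation}\label{hua}
\E_{j(j+1)/2}(a)\lesssim_\epsilon N^{j^2+\epsilon},\qquad 1\le j\le k.
\end{equation}
\end{theorem}

\begin{proof}
Rescale so that $\Delta^ka_n\ge1$. The left hand sides of the first $k-1$ equations in \eqref{system} take $O(N^{k(k-1)/2})$ values altogether. For each such value, the number of solutions of the corresponding inhomogeneous system is $\lesssim\int_{[0,1]^k}|f|^{2s}$, by the previous argument and the triangle inequality. This proves the first estimate. The sumset bound follows from Cauchy--Schwarz.

Since $\Delta^{k-1}a$ is strictly increasing, a downward induction shows that $[1,N]$ splits into $O(1)$ intervals on each of which $a$ or $-a$ is convex of order $j$. The quantity $\E_s^{1/2s}$ is the mean $L^{2s}$ norm of an exponential sum, so it is subadditive. Thus \eqref{hua} follows from the first estimate with $k$ replaced by $j$, the case $j=1$ being trivial.
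\end{proof}

At the cost of $N^\epsilon$, the $2^k-1$ summands in \eqref{hrr} are reduced to $k(k+1)/2$, with arbitrary signs. For $a_n=n^k$, \eqref{hua} is Bourgain's refinement \cite{Bo} of Hua's inequality. We see that it uses nothing about powers other than their convexity.

We do not prove Conjecture \ref{conj} in full, and we do not reach $r=2$ in Theorem \ref{main}. Section \ref{s7} explains where the argument stops.

\medskip

The frame of the proof is the bilinear iteration of Guo, Li, Yung and Zorin-Kranich \cite{GLYZ}, which is modeled on Wooley's nested efficient congruencing \cite{Wo2}. We also use the reduction of Bourgain and Guth \cite{BG}, and the repeated approximation by a model curve that goes back to Pramanik and Seeger \cite{PS}. Two new difficulties appear, since the $k$-th differences may be very unevenly distributed.

First, they may vary over so many scales that no affine map makes two given arcs both bounded and transverse. We show in Section \ref{s4} that the intervals responsible for this have lacunary spectra, so they decouple at the cost of $\log N$.

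Second, the $k$-th differences may concentrate on a short interval. The corresponding arc is then too thick, and one step of the iteration fails. We repair this by adding the $k$-th differences to the measure with which intervals are weighed. The loss in that step is then cancelled exactly by a gain in the next application of H\"older's inequality. This is done in Section \ref{s6}.

\section{Norms and interpolating polynomials}\label{s3}

Sections \ref{s3}--\ref{s6} contain the proof of Theorem \ref{main}. Implicit constants may always depend on $k$, but never on the sequences $a$ and $c$. We let $p_l=l(l+1)$, so $p=p_k$. The value of $r$ is chosen so that
\begin{equation}\label{r}
\Big(1-\frac2r\Big)\frac p2=\frac k{k-1}.
\end{equation}

Extend $a_n$ to all $n\in\Z$, keeping $\Delta^ka_n\ge1$. We encode the $k$-th differences in the measure
$$\mu=\sum_{i\in\Z}(\Delta^ka_i)\,\delta_{i+k/2}.$$
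Intervals are bounded intervals of $\R$, possibly reduced to a point, and $|I|$ denotes length. We write
$$f_I(x)=\sum_{n\in I\cap\Z}c_ne(\gamma(n)\cdot x).$$

Fix an even Schwartz function $\psi$ with $\psi(0)=1$, such that $\widehat\psi$ is nonnegative and supported in $[-\frac1p,\frac1p]$. Then $\psi\ge\frac12$ on $[-1,1]$, and $\widehat{\psi^p}$ is nonnegative and supported in $[-1,1]$. For functions of $x$ we use the abbreviations
$$\int F=\int_{\T^{k-1}\times\R}F(x)\psi(x_k)^p\,dx,\qquad\|F\|_p^p=\int|F|^p.$$
Expanding the product shows that, for $s=p/2$,
\begin{equation}\label{expand}
\int\prod_{i=1}^s|f_{I_i}|^2=\sum\Big(\prod_{i=1}^sc_{n_i}\overline{c_{n_{s+i}}}\Big)\widehat{\psi^p}\Big(\sum_{i=1}^s(a_{n_i}-a_{n_{s+i}})\Big).
\end{equation}
The sum is over the solutions of \eqref{system} with $n_i,n_{s+i}\in I_i$. We may therefore assume from now on that $c_n\ge0$. All terms in \eqref{expand} are then nonnegative, so the integral increases when the intervals are enlarged.

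Two symmetries preserve \eqref{expand}. We may subtract from $a_n$ a polynomial of degree less than $k$, and this does not change $\mu$. We may also replace $a_n$, $c_n$ with $(-1)^ka_{-n}$, $c_{-n}$. This reflects $\mu$, and allows us to exchange left and right.

Let $P_j$ be the polynomial of degree less than $k$ which agrees with $a$ at $j,\ldots,j+k-1$.

\begin{lemma}\label{newton}
We have
\begin{equation}\label{step}
P_{i+1}(t)-P_i(t)=\frac{\Delta^ka_i}{(k-1)!}\prod_{m=1}^{k-1}(t-i-m),
\end{equation}
and for integers $n\ge j$
\begin{equation}\label{remainder}
a_n-P_j(n)=\sum_{i=j}^{n-k}\Delta^ka_i\binom{n-i-1}{k-1}.
\end{equation}
In particular, if $j$ is the smallest integer in an interval $L$, then
\begin{equation}\label{flat}
|a_n-P_j(n)|\le|L|^{k-1}\mu(L),\qquad n\in L\cap\Z.
\end{equation}
\end{lemma}

\begin{proof}
Both sides of \eqref{step} vanish at $i+1,\ldots,i+k-1$. At $i+k$ the left side equals $a_{i+k}-P_i(i+k)$, which is $\Delta^ka_i$ since $\Delta^kP_i=0$. This proves \eqref{step}. If $n\ge j+k$, sum it over $j\le i\le n-k$ and use $a_n=P_{n-k+1}(n)$. If $n<j+k$, both sides of \eqref{remainder} are zero.
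\end{proof}

For real $N\ge1$, let $D(N)$ be the smallest constant such that
$$\int|f_I|^p\le D(N)\big(N^{1-\frac2r}\|c\|_{l^r(I)}^2\big)^{p/2}$$
for all sequences $a$, $c$ as above and all intervals with $|I|\le N$. Trivially $D(N)\lesssim N^{p/2}$. Let $\eta$ be the infimum of those $\alpha\ge0$ for which $D(N)\lesssim_\alpha N^\alpha$. Theorem \ref{main} amounts to $\eta=0$.

In what follows we fix an interval $I_0$ of length $N$ and normalize
\begin{equation}\label{norm}
\sum_{n\in I_0}c_n^r=N.
\end{equation}

\section{A bilinear reformulation of the problem}\label{s4}

\begin{definition}
Let $\frac{2k}N\le\nu\le\frac12$, and let $J_1,J_2\subset I_0$ be disjoint intervals. Let $Z$ consist of the points lying between them, at distance at least $\nu N$ from both. Let $M$ be the $\mu$-measure of the $k$-neighborhood of the convex hull of $J_1\cup J_2$. We call the pair $J_1,J_2$ \emph{$\nu$-balanced} if $M\le4\mu(Z)$.
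\end{definition}

Note that $M\ge1$. The definition asks that a fixed fraction of the curvature near the two arcs lies well between them.

\begin{proposition}\label{bil}
Assume $\eta>0$. There are $\beta>0$ and $C$ such that each $\nu$-balanced pair satisfies
$$\int|f_{J_1}f_{J_2}|^{p/2}\le C\nu^{-C}N^{\frac p2+\eta-\beta}.$$
\end{proposition}

The proof occupies the next two sections. We first derive Theorem \ref{main} from it, with the help of the following standard fact.

\begin{lemma}\label{lp}
Let $F_1,F_2,\ldots$ be finitely many Schwartz functions on $\R$. Assume $F_m$ is Fourier supported in $[u_m,v_m]\subset(0,\infty)$, with $u_{m+1}\ge4v_m$. Then
$$\Big\|\sum_mF_m\Big\|_{L^p(\R)}\lesssim\Big(\sum_m\|F_m\|_{L^p(\R)}^2\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $S$ be the Littlewood--Paley square function associated with the dyadic intervals. Each of these meets at most one $[u_m,v_m]$, so $S(\sum F_m)^2=\sum S(F_m)^2$. Now use Minkowski's inequality in $L^{p/2}$ and $\|SF\|_{L^p}\sim\|F\|_{L^p}$.
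\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $\eta>0$. Let $K$ be a large integer, and partition $I_0$ into $K$ intervals $I$ of equal length. At each point, either all terms $f_I$ not adjacent to the largest one are at most $1/K$ times as large, or they are not. In both cases
$$|f_{I_0}|\le\max\Big(4\max_I|f_I|,\ K^2\max_{I,I'}|f_If_{I'}|^{1/2}\Big),$$
where $I,I'$ are distinct and not adjacent. By H\"older's inequality and \eqref{norm},
$$\sum_I(N/K)^{1-\frac2r}\|c\|_{l^r(I)}^2\le N.$$
It follows that
\begin{equation}\label{bg}
\int|f_{I_0}|^p\le4^pD(N/K)N^{p/2}+K^{2p}\sum_{I,I'}\int|f_If_{I'}|^{p/2}.
\end{equation}

Fix such a pair $I,I'$. Let $\nu=N^{-\epsilon_0}$, with $0<\epsilon_0<\frac12$ to be chosen independently of $K$. We may assume that $N$ is large in terms of $K$ and $\epsilon_0$. Let $t_0$ be the midpoint of the gap between $I$ and $I'$, and let $m(t)$ be the $\mu$-measure of the closed interval with endpoints $t_0$ and $t$.

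Partition $I$ and $I'$ into intervals $J$ with $\frac12\nu N\le|J|\le\nu N$. Let $t_J^-$ and $t_J^+$ be the endpoints of the $\nu N$-neighborhood of $J$, with $t_J^-$ the one closer to $t_0$. Call $J$ \emph{tame} if
$$m(t_J^+)\le2m(t_J^-),$$
and \emph{steep} otherwise. Write accordingly $f_I=f_I^{\rm tame}+f_I^{\rm steep}$, and similarly for $I'$.

If $J_1\subset I$ and $J_2\subset I'$ are tame, then
$$M\le m(t_{J_1}^+)+m(t_{J_2}^+)\le2m(t_{J_1}^-)+2m(t_{J_2}^-)\le4\mu(Z).$$
So the pair is $\nu$-balanced. There are $O(\nu^{-2})$ pairs, and Proposition \ref{bil} gives
\begin{equation}\label{tame}
\int|f_I^{\rm tame}f_{I'}^{\rm tame}|^{p/2}\lesssim\nu^{-C-p}N^{\frac p2+\eta-\beta}.
\end{equation}

We next consider the steep intervals. By symmetry it suffices to treat those to the right of $t_0$, say in $I'$. Let $j$ be the smallest integer with $j+k/2\ge t_0$. Subtract $P_j$ from $a$. Then \eqref{remainder} shows that
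$$1\le m(t_J^-)\le a_n\le N^{k-1}m(t_J^+),\qquad n\in J\cap\Z.$$
Thus, as a function of $x_k$, $f_J(x)\psi(x_k)$ is Fourier supported in
$$\big[\tfrac12m(t_J^-),\,2N^{k-1}m(t_J^+)\big].$$

The intervals $[t_J^-,t_J^+]$ have bounded overlap, and $m$ more than doubles across each steep one. Hence if $J'$ lies to the right of $J$, and there are at least $C'\log N$ steep intervals between them, then
$$m(t_{J'}^-)\ge16N^{k-1}m(t_J^+).$$
The steep intervals therefore split into $O(\log N)$ families to which Lemma \ref{lp} applies. Using it in the variable $x_k$, and then Minkowski's inequality in the remaining variables, we find
$$\|f_{I'}^{\rm steep}\|_p\lesssim\log N\Big(\sum_J\|f_J\|_p^2\Big)^{1/2}.$$
Since $\sum_J(\nu N)^{1-2/r}\|c\|_{l^r(J)}^2\lesssim N$, the definition of $D(\nu N)$ implies
\begin{equation}\label{steep}
\int|f_{I'}^{\rm steep}|^p\lesssim_\epsilon\nu^\eta N^{\frac p2+\eta+\epsilon}.
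\end{equation}

Each partial sum of $f_{I_0}$ has $\|\cdot\|_p^p\lesssim_\epsilon N^{\frac p2+\eta+\epsilon}$. Combining this with \eqref{tame}, \eqref{steep} and Cauchy--Schwarz gives
$$\int|f_If_{I'}|^{p/2}\lesssim_\epsilon N^{\frac p2+\eta}\big(\nu^{-C-p}N^{-\beta}+\nu^{\eta/2}N^\epsilon\big).$$
Choose first $\epsilon_0$ and then $\epsilon$ small enough. We obtain $0<\eta'<\eta$, independent of $K$, such that \eqref{bg} becomes
$$D(N)\le4^pD(N/K)+C_KN^{\eta'}$$
for all $N\ge K$. Finally, take $K$ with $K^{\eta'}\ge2\cdot4^p$ and iterate. This gives $D(N)\lesssim N^{\eta'}$, contradicting the definition of $\eta$.
\end{proof}

\section{Decoupling in lower degree}\label{s5}

Fix a $\nu$-balanced pair $J_1,J_2$. We write $X\lessapprox Y$ if for each $\epsilon>0$ there is $C$ such that $X\le C\nu^{-C}N^\epsilon Y$. This $C$ may depend on $\epsilon$, $k$ and on the exponents $b$, $b'$ appearing below, but on nothing else. We may assume $N\ge k^2$.

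For $0\le b\le1$ and an interval $I$ with $|I|\le N^{1-b}$, contained in $J_1$ or $J_2$, define the weight
\begin{equation}\label{weight}
w_b(I)=N^{-b}+\frac{\mu(I)}M+\frac1N\sum_{n\in I}c_n^r.
\end{equation}
Note that $N^{-b}\le w_b(I)\le3$.

In this section $I$ and $I'$ are intervals contained in different members of the pair. We assume $|I'|\le N^{1-b}$, with $0<b\le\frac1{2k}$. Fix $1\le l\le k-1$ and let
\begin{equation}\label{sigma}
\sigma=\begin{cases}N^{-\frac{k-l+1}lb},&l\ge2,\\ N^{-(k-1)b}\,w_b(I'),&l=1.\end{cases}
\end{equation}
In both cases $\sigma^l\ge N^{-1/2}$ and $\sigma N\ge k$. For $L\subset I$ write
$$\langle L\rangle=\int|f_L|^{p_l}|f_{I'}|^{p-p_l}.$$

\begin{proposition}\label{lower}
Let $\mathcal L$ be the partition of $I$ into the smallest possible number of equal intervals of length at most $\sigma N$. Then
$$\langle I\rangle^{2/p_l}\lessapprox\sum_{L\in\mathcal L}\langle L\rangle^{2/p_l}.$$
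\end{proposition}

By symmetry we may assume that $I'$ lies to the left of $I$, and that it contains an integer. Let $j'$ be the smallest one. We use the variable $u=u(t)=(t-j')/N$. Define the projected points
$$\Gamma(n)=\Big(u(n)^{k-l+1},\ldots,u(n)^{k-1},\frac{a_n-P_{j'}(n)}{MN^{k-1}}\Big)\in\R^l.$$
When $l=1$ only the last entry is present. For each integer $j\in I$, the polynomial curve
$$\Gamma_j(u)=\Big(u^{k-l+1},\ldots,u^{k-1},\frac{P_j(t)-P_{j'}(t)}{MN^{k-1}}\Big)$$
will serve as a model for $\Gamma$ near $j$. The next lemma is where the balance of the pair is used.

\begin{lemma}\label{wronskian}
The derivatives of $\Gamma_j$ are $O(1)$ on $[0,2]$. At the point $u_j=u(j+k-1)$ we have
$$\big|\det\big(\Gamma_j'(u_j),\ldots,\Gamma_j^{(l)}(u_j)\big)\big|\gtrsim\nu^{C},$$
with $C$ depending only on $k$.
\end{lemma}

\begin{proof}
By \eqref{step}, the last entry of $\Gamma_j$ is
$$\frac1{(k-1)!}\sum_{i=j'}^{j-1}\frac{\Delta^ka_i}M\prod_{m=1}^{k-1}\big(u-u(i+m)\big).$$
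The coefficients $\Delta^ka_i/M$ are positive and add up to at most 1. This proves the first claim.

By Rolle's theorem, the derivative of the $i$-th product is a positive constant multiple of
$$g_i(u)=\prod_{m=1}^{k-2}(u-v_m),\qquad v_m\in[u(i+1),u(i+k-1)]\subset[0,u_j].$$
The determinant is linear in the last entry. Up to a positive constant depending on $k$ and $l$, it is thus the sum over $i$ of $\Delta^ka_i/M$ times the Wronskian of $u^{k-l},\ldots,u^{k-2},g_i$. After factoring out $u^{k-l}$ from each function, this Wronskian becomes a positive constant multiple of
$$u^{l(k-l)}\,\frac{d^{l-1}}{du^{l-1}}\big(u^{l-k}g_i(u)\big).$$

Write $u^{l-k}g_i(u)=u^{l-2}G(1/u)$, with $G(z)=\prod_m(1-v_mz)$. We use the identity
$$\frac{d^{l-1}}{du^{l-1}}\big(u^{l-2}G(1/u)\big)=(-1)^{l-1}u^{-l}G^{(l-1)}(1/u),$$
which is checked on monomials. Its right hand side equals
$$(l-1)!\,u^{-l}\sum_{\substack{S\subset\{1,\ldots,k-2\}\\|S|=l-1}}\ \prod_{m\in S}v_m\prod_{m\notin S}\Big(1-\frac{v_m}u\Big).$$
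At $u=u_j$ all terms are nonnegative, so there is no cancellation in the sum over $i$. If $i+k/2\in Z$, then $v_m\ge\nu/2$ and $u_j-v_m\ge\nu/2$. Since also $\nu\le u_j\le2$, the Wronskian for such an $i$ is $\gtrsim\nu^C$. The coefficients of these indices add up to $\mu(Z)/M\ge\frac14$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
We may assume $|I|>\sigma N$, so the members of $\mathcal L$ have length at least $\sigma N/2$.

\smallskip
\emph{Step 1. Adding $l$ variables.} By \eqref{flat} and \eqref{sigma}, we have $|\Gamma(n)|\lesssim\sigma^l$ for $n\in I'$. Each entry of $\Gamma(n)$ is a linear combination of $1,n,\ldots,n^{k-1},a_n$. The coefficient of $a_n$ is at most $1/N\le\sigma^l$. It follows that for each solution of \eqref{system} contributing to $\langle L\rangle$, the $p_l$ variables that lie in $L$ satisfy
\begin{equation}\label{small}
\Big|\sum\pm\Gamma(n_i)\Big|\le C_1\sigma^l.
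\end{equation}
The signs are those in \eqref{system}, and $C_1$ depends only on $k$.

Let $\chi$ be an even Schwartz function on $\R^l$, with $\widehat\chi$ nonnegative, compactly supported, and positive on the closed ball $B(0,C_1)$. Then $\widehat{\chi^{p_l}}\sim1$ on this ball. Define
$$F_L(x,y)=\sigma^{l^2/p_l}\chi(\sigma^ly)\sum_{n\in L\cap\Z}c_ne\big(\gamma(n)\cdot x+\Gamma(n)\cdot y\big).$$
Expand as in \eqref{expand}. The integration in $y$ multiplies each nonnegative term by $\widehat{\chi^{p_l}}(\sigma^{-l}\sum\pm\Gamma(n_i))$. Thus \eqref{small} gives
\begin{equation}\label{lift}
\langle L\rangle\sim\int\|F_L(x,\cdot)\|_{L^{p_l}(\R^l)}^{p_l}\,|f_{I'}(x)|^{p-p_l}.
\end{equation}
For each $x$, the function $F_L(x,\cdot)$ is Fourier supported in the $O(\sigma^l)$-neighborhood of $\Gamma(L\cap\Z)$.

\smallskip
\emph{Step 2. One application of decoupling.} Given $0<\epsilon<1$, let
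$$\theta=\lceil N^\epsilon\rceil^{-1},\qquad\theta_0=\nu^{C_2}\theta^l,$$
with $C_2$ large in terms of $k$. Partition $I$ into $O(1/\theta_0)$ intervals $L_0$, each of which either is a single point or satisfies
$$|L_0|\le\theta_0N,\qquad\mu(L_0)\le\theta_0M.$$

Let $L\subset L_0$ have length $hN$, with $h\ge\sigma/\theta_0$. Let $j$ be its smallest integer. For $n\in L$, \eqref{flat} gives
$$|\Gamma(n)-\Gamma_j(u(n))|\le\theta_0h^{k-1}\le\theta_0h^l.$$
Since $|u(n)-u_j|\le h\le\theta_0$, Taylor's formula shows that
$$\Gamma(n)=\Gamma_j(u_j)+\sum_{m=1}^l\frac{h^m\,\Gamma_j^{(m)}(u_j)}{m!}\,\tau^m+O(\theta_0h^l),\qquad\tau=\frac{u(n)-u_j}h.$$
Also, $\sigma^l\le\theta_0h^l$.

By Lemma \ref{wronskian}, the affine map taking the main term to $(\tau,\ldots,\tau^l)$ has linear part of norm $\lesssim\nu^{-C}h^{-l}$. If $C_2$ is large enough, it takes the $O(\sigma^l)$-neighborhood of $\Gamma(n)$ into the $\theta^l$-neighborhood of $(\tau,\ldots,\tau^l)$. Partition $L$ into $1/\theta$ equal intervals $L'$. Theorem \ref{dec} applies, and gives for each $x$
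$$\|F_L(x,\cdot)\|_{L^{p_l}(\R^l)}\lesssim_\epsilon\theta^{-\epsilon}\Big(\sum_{L'}\|F_{L'}(x,\cdot)\|_{L^{p_l}(\R^l)}^2\Big)^{1/2}.$$
By \eqref{lift} and Minkowski's inequality in $L^{p_l/2}$,
\begin{equation}\label{onestep}
\langle L\rangle^{2/p_l}\lesssim_\epsilon\theta^{-2\epsilon}\sum_{L'}\langle L'\rangle^{2/p_l}.
\end{equation}

\smallskip
\emph{Step 3. Iteration.} Starting with $L_0$, apply \eqref{onestep} until the intervals are shorter than $\sigma N/\theta_0$. This takes at most $1/\epsilon+1$ steps, so the total cost is $O_\epsilon(N^{O(\epsilon)})$.

The final intervals $L'$ have length at least $\theta\sigma N$, unless no step was made and $L'=L_0$. So each $L'$ meets $O(1/\theta_0)$ members of $\mathcal L$, and each member of $\mathcal L$ meets $O(1/\theta)$ of the intervals $L'\subset L_0$. The quantity $\langle L\rangle^{1/p_l}$ is subadditive in $L$, and by \eqref{expand} it is increasing. Hence
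$$\langle L_0\rangle^{2/p_l}\lesssim_\epsilon\frac{N^{O(\epsilon)}}{\theta\theta_0}\sum_{L\in\mathcal L}\langle L\rangle^{2/p_l}.$$
Summing over the $O(1/\theta_0)$ intervals $L_0$, we get the result with a constant $O_\epsilon(\nu^{-O(1)}N^{O(\epsilon)})$.
\end{proof}

\section{Proof of Proposition \ref{bil}}\label{s6}

We first record what the definition of $\eta$ says about one interval. If $|I'|\le N^{1-b}$ and $w=w_b(I')$, then $\sum_{n\in I'}c_n^r\le Nw$. Using \eqref{r} we get
\begin{equation}\label{single}
\begin{aligned}
\int|f_{I'}|^p&\lessapprox N^{(1-b)\eta}\big(N^{(1-b)(1-\frac2r)}(Nw)^{\frac2r}\big)^{p/2}\\
&=N^{\frac p2+(1-b)\eta}\,w^{p/2}\,(N^bw)^{-\frac k{k-1}}.
\end{aligned}
\end{equation}
The last factor is at most 1, and it is small when $I'$ carries more than its share of $\mu$.

For $1\le l\le k-1$ and $0\le b',b\le1$, let $B_l(b',b)$ be the infimum of those $B\ge0$ for which
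$$\int|f_I|^{p_l}|f_{I'}|^{p-p_l}\lessapprox N^{\frac p2+B}\,w_{b'}(I)^{\frac{p_l}2}\,w_b(I')^{\frac{p-p_l}2}.$$
This is required uniformly over all $N$, $\nu$, $a$, $c$ and all $\nu$-balanced pairs. The intervals $I$, $I'$ lie in different members of the pair, in either order, and satisfy $|I|\le N^{1-b'}$, $|I'|\le N^{1-b}$. By H\"older's inequality and \eqref{single}, we have $B_l(b',b)\le\eta$.

For small $b>0$ let
$$b_l=\frac{k-l+1}l\,b,\qquad A_l(b)=\sup_{0\le b'\le b_l}B_l(b',b),\qquad A_0(b)=(1-b)\eta.$$

\begin{lemma}\label{rec}
For $1\le l\le k-1$ and $b$ small enough,
$$A_l(b)\le\frac1{k-l+1}A_{k-l}(b_l)+\frac{k-l}{k-l+1}A_{l-1}(b).$$
\end{lemma}

\begin{proof}
As in \cite{GLYZ}, we use H\"older's inequality in the form
\begin{equation}\label{holder}
\begin{aligned}
\int|f_L|^{p_l}|f_{I'}|^{p-p_l}\le{}&\Big(\int|f_{I'}|^{p_{k-l}}|f_L|^{p-p_{k-l}}\Big)^{\frac1{k-l+1}}\\
&\times\Big(\int|f_L|^{p_{l-1}}|f_{I'}|^{p-p_{l-1}}\Big)^{\frac{k-l}{k-l+1}}.
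\end{aligned}
\end{equation}
The exponents match, since $p-p_{k-l}+(k-l)p_{l-1}=(k-l+1)p_l$.

Let $b'\le b_l$, $|I|\le N^{1-b'}$ and $|I'|\le N^{1-b}$. If $I$ is partitioned into $O(N^{b_l-b'})$ intervals $L$ with $|L|\le N^{1-b_l}$, then \eqref{weight} shows that
\begin{equation}\label{additive}
\sum_Lw_{b_l}(L)\lesssim w_{b'}(I).\end{equation}
We will also use that $b\le\frac{l+1}{k-l}b_l$, which implies
\begin{equation}\label{swap}
B_{k-l}(b,b_l)\le A_{k-l}(b_l).
\end{equation}

Assume first $l\ge2$. Then $\sigma=N^{-b_l}$, so Proposition \ref{lower} and \eqref{additive} give $B_l(b',b)\le B_l(b_l,b)$. By \eqref{holder},
$$B_l(b_l,b)\le\frac1{k-l+1}B_{k-l}(b,b_l)+\frac{k-l}{k-l+1}B_{l-1}(b_l,b).$$
The lemma follows from \eqref{sw&#97;p} and the inequality $b_l\le b_{l-1}$.

Assume now $l=1$, so that $p_1=2$ and $b_1=kb$. Let $w=w_b(I')$. Proposition \ref{lower} only takes us to intervals of length at most $\sigma N=N^{1-kb}\cdot N^bw$. Divide each of them into the smallest possible number of equal intervals $L$ with $|L|\le N^{1-kb}$. This number is at most $2N^bw$, and \eqref{additive} applies to the resulting partition of $I$. By Cauchy--Schwarz,
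\begin{equation}\label{loss}
\int|f_I|^2|f_{I'}|^{p-2}\lessapprox N^bw\sum_L\int|f_L|^2|f_{I'}|^{p-2}.
\end{equation}

When $l=1$, the last factor in \eqref{holder} is $(\int|f_{I'}|^p)^{\frac{k-1}k}$, and we estimate it by \eqref{single}. For the first factor we use \eqref{swap}, noting that $p-p_{k-1}=2k$. We find
$$\int|f_L|^2|f_{I'}|^{p-2}\lessapprox N^{\frac p2+\frac1kA_{k-1}(b_1)+\frac{k-1}kA_0(b)}\,w_{b_1}(L)\,w^{\frac{p-2}2}\,(N^bw)^{-1}.$$
The factor $(N^bw)^{-1}$ cancels the loss in \eqref{loss}. It remains to sum over $L$ using \eqref{additive}.
\end{proof}

The recursion now has the same form as for the moment curve, and we conclude as in \cite{GLYZ}. Let
$$\alpha_l=\liminf_{b\to0^+}\frac{\eta-A_l(b)}b\in[0,\infty],$$
so that $\alpha_0=\eta$. Lemma \ref{rec} implies
$$\alpha_l\ge\frac1l\,\alpha_{k-l}+\frac{k-l}{k-l+1}\,\alpha_{l-1},\qquad1\le l\le k-1.$$
Add these inequalities. For $1\le m\le k-1$, the total coefficient of $\alpha_m$ on the right is $\frac1{k-m}+\frac{k-m-1}{k-m}=1$. Thus
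$$\sum_{m=1}^{k-1}\alpha_m\ge\sum_{m=1}^{k-1}\alpha_m+\frac{k-1}k\,\eta.$$
Since $\eta>0$, we must have $\alpha_l=\infty$ for some $l$. Fix such an $l$, and fix a small $b>0$ with
$$A_l(b)\le\eta-(p+1)b.$$

Partition $J_2$ into $O(N^b)$ intervals of length at most $N^{1-b}$. The triangle inequality, the definition of $B_l(0,b)$ and the fact that all weights are at most 3 give
$$\int|f_{J_1}|^{p_l}|f_{J_2}|^{p-p_l}\lessapprox N^{pb}N^{\frac p2+A_l(b)}\le N^{\frac p2+\eta-b}.$$
The same bound holds with $J_1$ and $J_2$ interchanged. By Cauchy--Schwarz, it also holds for $\int|f_{J_1}f_{J_2}|^{p/2}$. This proves Proposition \ref{bil} with $\beta=b/2$, and with it Theorem \ref{main}. \qed

\section{General convex curves and other questions}\label{s7}

The assumption $r>2$ was used only once. It produced the factor $(N^bw)^{-k/(k-1)}$ in \eqref{single}, which paid for \eqref{loss}. When $r=2$ this factor disappears, and our argument does not cover coefficients that concentrate on the same sparse set as $\mu$.

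\begin{question}
Does Theorem \ref{main} hold with $r=2$?
\end{question}

For now we have the following. Apply Theorem \ref{main} to $c=1_B$, for a nonempty $B\subset\{1,\ldots,N\}$, and use \eqref{r}. With $s=\frac{k(k+1)}2$, the number of solutions of \eqref{system} in $B$ is
$$\lesssim_\epsilon N^\epsilon|B|^s\,(N/|B|)^{\frac k{k-1}}.$$

The special form of the first $k-1$ coordinates was essential in Section \ref{s5}. It guarantees that the projected points are separated and curved at a definite rate at all scales. On a general curve as in Conjecture \ref{conj}, the points may cluster so fast that the lower degree decouplings make too little progress for the iteration to close. When $k=2$, the interlacing argument of \cite{CDW} is insensitive to such clustering. It would be interesting to combine it with the method used here.

Finally, for $a_n=n^k$ the bound $\E_s(a)\lesssim_\epsilon N^{2s-k+\epsilon}$ is expected to hold as soon as $s\ge k$. We do not know whether general convex sequences need many more summands.

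\begin{question}
What is the order of growth of the smallest $s=s(k)$ such that $\E_s(a)\lesssim_\epsilon N^{2s-k+\epsilon}$ for all sequences that are convex of order $k$?
\end{question}

The diagonal solutions and Theorem \ref{energy} show that $k\le s(k)\le\frac{k(k+1)}2$.

\end{document}
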